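\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{thmtools,thm-restate}
\usepackage[noabbrev,capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An Approximation Scheme for Near Neighbors in $\ell_p$:\\ Applications of Trigraphs to Similarity Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $1\le p\le 2$ and every fixed $\eps>0$, the $(1+\eps)$-near neighbor problem on $n$ points of $\ell_p^d$ can be solved with polynomial space and with query time polynomial in $d$ and $\log n$. For $p>2$, the known data structures have an approximation factor bounded away from $1$. We remove this restriction. For every fixed $p>2$, we give a $(1+\eps)$-near neighbor data structure of size $\widetilde O(d)\cdot n^{O(\eps^{-p})}$, whose query time is almost linear in $d$ and logarithmic in $n$.

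The proof follows the idea behind the Dense Neighborhood Lemma of Bourneuf, Charbit and Thomass\'e. Pairs at distance between $1$ and $1+\eps$ are treated as the red edges of a trigraph, and inside a ball of bounded radius this trigraph has a complexity which does not depend on the dimension. We show that in $\ell_p$ it can be represented on a Euclidean sphere with sensitivity $\Omega(\eps^{p/2})$, using different maps for data points and for queries.

The exponent $\eps^{-p}$ is optimal for one-probe data structures. We also obtain almost linear space with sublinear query time, and an approximation scheme for all iterated norms $\ell_{p_k}(\cdots(\ell_{p_1}))$ with fixed finite exponents.
\end{abstract}

\section{Introduction}

Fix a norm on $\R^d$, a radius $r>0$ and a tolerance $\eps\in(0,1]$. The \emph{$(1+\eps)$-near neighbor problem} asks to preprocess a set $P$ of $n$ points for the following task. Given a query $q$ at distance at most $r$ from some point of $P$, return with probability at least $2/3$ a point of $P$ at distance at most $(1+\eps)r$ from $q$. Approximate nearest neighbor search reduces to this problem in every metric space~\cite{HIM12}.

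Indyk and Motwani~\cite{IM98} and Kushilevitz, Ostrovsky and Rabani~\cite{KOR00} showed that in $\ell_1$ and $\ell_2$ any fixed tolerance removes the curse of dimensionality: polynomial space suffices for a query time polynomial in $d$ and $\log n$. The same holds for all $p\in[1,2]$. To our knowledge, the existence of such an approximation scheme has remained open for every $p\in(2,\infty)$, including $p=3$ and $p=4$.

The problem is naturally stated on a \emph{trigraph}. Join a data point and a query by an \emph{edge} if their distance is at most $r$, and by a \emph{red edge} if it lies in $(r,(1+\eps)r]$. A query is promised to have an edge, and may be answered with a red edge. Bourneuf, Charbit and Thomass\'e~\cite{BCT25}, building on the partial concept classes of~\cite{AHHM21}, used this asymmetry for covering problems. Their Dense Neighborhood Lemma (DNL) covers a finite Euclidean set whose unit balls are all dense by a number of balls of radius $1+\eps$ that is independent of the dimension. Their proof restricts to a ball of bounded radius, represents the trigraph there in a Hamming cube with a gap depending only on $\eps$, and then samples. We carry out these three steps in $\ell_p$, and obtain the following result.

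\begin{restatable}{theorem}{main}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $2<p<\infty$ and $0<\eps\le 1$, and set
\[
\kappa=\frac{p}{p-2}\left(\frac{C}{\eps}\right)^{p}.
\]
The $(1+\eps)$-near neighbor problem on $n$ points of $\ell_p^d$ has a data structure with space and preprocessing time $O\big(n^{\kappa}d\log^2(2d)\big)$, and with query time $O\big(\kappa\eps^{-1}d\log^2(2d/\eps)\log n\big)$.
\end{restatable}

We now review what was known, and then describe the parts of the proof.

\subsection{Near neighbor search beyond \texorpdfstring{$p=2$}{p=2}}

The classical data structures compress every point to a short sketch from which distances can be estimated. For $p>2$ this is impossible on the whole space, since a constant factor estimate needs a number of bits polynomial in $d$~\cite{BJKS04}. Other methods were therefore developed.

Indyk~\cite{Ind01} obtained approximation $O(\log\log d)$ for $\ell_\infty$, and Andoni~\cite{And09} extended this to $\ell_p$. The Mazur map gives approximation $2^{O(p)}$, as shown by Naor and Rabani (unpublished) and by Bartal and Gottlieb~\cite{BG19}. Krauthgamer, Petruschka and Sapir~\cite{KPS25} reached $p^{O(1)}$ by applying this map recursively. With query time a small power of $n$, nonlinear spectral gaps give approximation $O(p)$~\cite{ANNRW18,KNT21}. In the same regime, Bao et al.~\cite{Bao25} achieve any approximation $c$ above an absolute constant, with space $n^{O(p/c)}$. These results depend better on $p$ than \cref{thm:main}, but none of them allows the approximation factor to tend to $1$.

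\subsection{Representing the local trigraph}

Take $r=1$. The \emph{local trigraph} is the above trigraph restricted to the ball of radius $5$. A \emph{representation with sensitivity $\sigma$} maps data points and queries to a Euclidean sphere so that every edge becomes shorter than every non-edge by at least $\sigma$. Nothing is required of red edges. This is the notion of spherical trigraph of~\cite{BCT25}, except that the two sides may use different maps.

\begin{restatable}{theorem}{representation}\label{thm:rep}
There is an absolute constant $C_0$ such that, for $2<p<\infty$ and $0<\eps\le1$, the local trigraph of $\ell_p^d$ has a representation of cost $O(d\eps^{-1}\log(2d/\eps))$ whose sensitivity satisfies $\sigma^{-2}\le \frac{p}{p-2}(C_0/\eps)^p$.
\end{restatable}

Here the cost bounds the time needed to compute the maps. The idea is visible for $p=4$, where
\[
\norm{x-y}_4^4=\norm{x}_4^4+\norm{y}_4^4+\sum_i\big(-4x_i^3y_i+6x_i^2y_i^2-4x_iy_i^3\big).
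\]
For $x,y$ in the unit ball, $\sum x_i^2y_i^2$ is an inner product of two vectors of bounded Euclidean norm. The term $\sum x_i^3y_i$ is the difficult one, because $\norm{y}_2$ can be as large as $d^{1/4}$. However, the coordinates where $|x_i/y_i|$ lies outside $[\eta,1/\eta]$ contribute only $O(\eta)$ to it. Discarding them misclassifies only pairs close to the threshold, and these pairs are red. On the remaining coordinates, $x_i^3y_i$ equals $x_i^2y_i^2$ times a bounded ratio. This ratio can be read from a bounded inner product, provided that $x$ records the order of magnitude of $x_i$ and that $y$ prepares an answer for each order of magnitude close to its own.

The weights $|x_i|^{p/2}$ in our construction are those of the Mazur map. The closest earlier result is due to Ivanov, Jung and Nasz\'odi~\cite{IJN26}, who linearize the $p$-th power of the distance to obtain dimension-free bounds on the VC-dimension of expanded balls in $L_p$. A bound on the VC-dimension does not by itself tell a query how to find its answer. For this we use an explicit Euclidean representation.

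\subsection{Clustering the queries}

The clustering form of DNL groups vertices according to their behavior on a random sample. We do the same with queries, using a sample of $O(\sigma^{-2}\log n)$ hyperplanes, and store one answer for each cluster as in~\cite{KOR00}. This solves the problem when the query is already known to lie near a given center. Such a center is found by repeatedly using the same tables at decreasing scales, a strategy which goes back to~\cite{BG19,KPS25}. The argument works for any norm.

\begin{restatable}{theorem}{reduction}\label{thm:reduction}
Let $\norm{\cdot}$ be a norm on $\R^d$ with $\norm{x}_\infty\le\norm{x}\le\norm{x}_1$ for all $x$. Suppose that its local trigraph with tolerance $\eps$ has a representation of sensitivity $\sigma$ and cost $T$. Then the $(1+\eps)$-near neighbor problem has a data structure with space and preprocessing time $n^{O(\sigma^{-2})}\,T\log(2d)$, and with query time $O(\sigma^{-2}T\log(2d)\log n)$.
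\end{restatable}

\cref{thm:main} follows from \cref{thm:rep,thm:reduction}. Space can then be traded for query time. Below, $\widetilde O(d)$ hides powers of $\log d$.

\begin{restatable}{corollary}{linear}\label{cor:linear}
Fix $p>2$ and $\eps,\alpha\in(0,1]$, and let $\kappa$ be as in \cref{thm:main}. The $(1+\eps)$-near neighbor problem in $\ell_p^d$ can be solved with space and preprocessing time $\widetilde O(d)\cdot n^{1+\alpha}$ and query time $\widetilde O(d)\cdot n^{1-\alpha/\kappa}\log n$.
\end{restatable}

\subsection{Optimality of the exponent}

When the points and the query lie in a fixed ball of radius $5r$, our data structure reads a single cell from a table of at most $n^{\kappa}$ cells. We show that this number of cells cannot be much reduced. The hard instance adapts the one used by Andoni, Indyk and P\u{a}tra\c{s}cu~\cite{AIP06} to prove that the exponent $\eps^{-2}$ is necessary in $\ell_2$.

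\begin{restatable}{theorem}{lowerbound}\label{thm:lower}
Let $2<p<\infty$ and $0<\eps\le 1/(100p)$, and let $n$ be large enough in terms of $p$ and $\eps$. For some $d=O(\eps^{-p}\log n)$, every one-probe data structure for the $(1+\eps)$-near neighbor problem on at most $n$ points of $\ell_p^d$, with cells of at most $n^{1/4}$ bits, has at least $n^{(20\eps)^{-p}/40}$ cells. This holds even if the points and the query lie in the ball of radius $2r$ around the origin.
\end{restatable}

In particular, the sensitivity in \cref{thm:rep} has the right order in $\eps$. The lower bound concerns one probe only. We do not know if polylogarithmically many probes allow a smaller exponent.

\subsection{Iterated norms}

For a normed space $X$, let $\ell_p^e(X)$ be the space $X^e$ with the norm $(\sum_i\norm{x_i}_X^p)^{1/p}$. Starting from $X=\R$ and repeating this operation gives the \emph{iterated norms}, for which Andoni~\cite{And09} obtained an approximation polynomial in $\log\log n$ at fixed depth. Our argument can be iterated as well, at the price of less explicit constants.

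\begin{restatable}{theorem}{iterated}\label{thm:iterated}
Fix $p_1,\dots,p_k\in[1,\infty)$ and $\eps\in(0,1]$. The $(1+\eps)$-near neighbor problem in $\ell_{p_k}^{d_k}(\cdots(\ell_{p_1}^{d_1}))$ can be solved with space and preprocessing time $(nd)^{O(1)}$ and query time $(2d)^{O(1)}\log n$, where $d=d_1\cdots d_k$.
\end{restatable}

\subsection*{Organisation of the paper}

\cref{sec:prelim} fixes the definitions. The representation of $\ell_p$ is constructed in \cref{sec:rep}, and is turned into a data structure in \cref{sec:ds}. The lower bound is proved in \cref{sec:lower}, and iterated norms are treated in \cref{sec:iterated}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model.}
We assume $n\ge2$ and $0<\eps\le1$, and $\log$ denotes the logarithm in base $2$. Arithmetic on reals, powers, logarithms, floors, and sampling from the uniform and normal distributions take unit time. Success probabilities refer to the randomness of the preprocessing, for each fixed set $P$ and query $q$.

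\paragraph{Local trigraphs.}
Given a norm on $\R^d$, let $\mathcal B=\{x:\norm{x}\le5\}$. The \emph{local trigraph} with tolerance $\eps$ is bipartite, and each side is a copy of $\mathcal B$. We write $x$ for a vertex on the data side and $y$ for a vertex on the query side. The pair $xy$ is an \emph{edge} if $\norm{x-y}\le1$, a \emph{red edge} if $1<\norm{x-y}\le1+\eps$, and a \emph{non-edge} otherwise.

\paragraph{Representations.}
Let $d_S$ denote the angle between two unit vectors. A \emph{representation with sensitivity $\sigma$} is a pair of maps $u,v$ from $\mathcal B$ to the Euclidean unit sphere of some $\R^D$ such that
\[
d_S(u(x'),v(y'))\ \ge\ d_S(u(x),v(y))+\sigma
\]
for every edge $xy$ and every non-edge $x'y'$. It has \emph{cost} $T$ if $d,D\le T$ and if $u$, $v$ and the norm can be evaluated in time $O(T)$.

\paragraph{Normalization.}
It is enough to construct vectors of bounded length, thanks to a padding trick from inner product search~\cite{NS15}.

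\begin{lemma}\label{lem:pad}
Let $a,b:\mathcal B\to\R^D$ satisfy $\norm{a(x)}_2\le A$ and $\norm{b(y)}_2\le A'$ for all $x,y$. Suppose that $\ip{a(x')}{b(y')}\ge\ip{a(x)}{b(y)}+\gamma$ for every edge $xy$ and every non-edge $x'y'$, where $\gamma>0$. Then there is a representation in $\R^{D+2}$ with sensitivity $\gamma/(AA')$, which is computed from $a,b$ in time $O(D)$.
\end{lemma}

\begin{proof}
Set
\[
u(x)=\Big(\tfrac{a(x)}{A},\ \sqrt{1-\tfrac{\norm{a(x)}_2^2}{A^2}},\ 0\Big),\qquad
v(y)=\Big(-\tfrac{b(y)}{A'},\ 0,\ \sqrt{1-\tfrac{\norm{b(y)}_2^2}{A'^2}}\Big).
\]
These are unit vectors with $\ip{u(x)}{v(y)}=-\ip{a(x)}{b(y)}/(AA')$. The conclusion follows since $\arccos s-\arccos t\ge t-s$ for $-1\le s\le t\le1$.
\end{proof}

\section{The local trigraph of \texorpdfstring{$\ell_p$}{lp}}\label{sec:rep}

In this section $p>2$, and we prove \cref{thm:rep}. All the work takes place in a single coordinate. We want to express the cross term
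\[
F(s,t)=|s-t|^p-|s|^p-|t|^p
\]
as an inner product of two vectors whose squared lengths are proportional to $|s|^p$ and $|t|^p$. These lengths will then add up to a bounded total over the $d$ coordinates.

\begin{lemma}\label{lem:scalar}
Let $0<\eta\le1/2$ and $\Lambda=8p^49^p\frac{p}{p-2}\eta^{2-p}$. There are a rounding $s\mapsto\hat s$ of $[-5,5]$ with $|\hat s|\le|s|$, and maps $\phi,\psi:[-5,5]\to\R^K$ with $K=O(\eta^{-1}\log(2d/\eta))$, all computable in time $O(K)$, such that for all $s,t$:
\begin{enumerate}
\item[(a)] $|\hat s|^p+|t|^p+\ip{\phi(s)}{\psi(t)}=c^p$ for some $c\ge0$ with $\big|c-|s-t|\big|\le5\eta(|s|+|t|)+\eta/d$;
\item[(b)] $\norm{\phi(s)}_2^2\le2|s|^p$ and $\norm{\psi(t)}_2^2\le\Lambda|t|^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=\lceil1/\eta\rceil$ and $j_0=\lfloor\log(\eta/d)\rfloor$. For integers $j_0\le j\le2$ and $0\le h<N$, put $g_{j,h}=2^j(1+h/N)$. We index the standard basis of $\R^K$ as $e_{\theta,j,h}$, where $\theta\in\{-1,1\}$ and $j,h$ range as above.

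If $|s|<2^{j_0}$, set $\hat s=0$ and $\phi(s)=0$. Otherwise, let $\theta$ be the sign of $s$, and let $g_{j,h}$ be the largest of our numbers which is at most $|s|$. We call $j$ the \emph{level} of $s$, and set $\hat s=\theta g_{j,h}$ and
\[
\phi(s)=2^{jp/2}\Big(e_{\theta,j,0}+N^{-1/2}\sum_{i=1}^{h}e_{\theta,j,i}\Big).
\]
In both cases,
\begin{equation}\label{eq:round}
|s-\hat s|\le\eta|s|+\eta/d\qquad\text{and}\qquad\norm{\phi(s)}_2^2\le2|s|^p.
\end{equation}

Let $J(t)$ be the set of levels $j$ such that $\eta|t|\le2^j\le|t|/\eta$. Define
\[
\psi(t)=\sum_{\theta=\pm1}\ \sum_{j\in J(t)}2^{-jp/2}\Big(F(\theta g_{j,0},t)\,e_{\theta,j,0}+N^{1/2}\sum_{i=1}^{N-1}\big(F(\theta g_{j,i},t)-F(\theta g_{j,i-1},t)\big)e_{\theta,j,i}\Big).
\]

We first prove (a). If $s$ has a level in $J(t)$, the sum defining $\ip{\phi(s)}{\psi(t)}$ telescopes to $F(\hat s,t)$, so $c=|\hat s-t|$. The same value of $c$ is obtained when $\hat s=0$.

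In the remaining case, $s$ has a level $j\notin J(t)$. The inner product is then zero, and $c=(|\hat s|^p+|t|^p)^{1/p}$. Let $\mu$ and $\nu$ be the larger and the smaller of $|\hat s|$ and $|t|$. Either $|\hat s|<2^{j+1}<2\eta|t|$ or $|t|<\eta2^j\le\eta|\hat s|$, so $\nu\le2\eta\mu$. Both $c$ and $|\hat s-t|$ lie in $[\mu-\nu,\mu+\nu]$, so they differ by at most $4\eta\mu\le4\eta(|s|+|t|)$. Together with \eqref{eq:round}, this gives (a) in all cases.

It remains to bound the length of $\psi(t)$. We may assume $t\ne0$, since $\psi(0)=0$. Fix $j\in J(t)$ and let $\mu_j=\max(2^j,|t|)$. The function $z\mapsto|z|^p$ has second derivative $p(p-1)|z|^{p-2}$. Hence, for $|s|\le2^{j+1}$,
\[
\Big|\frac{\partial F}{\partial s}(s,t)\Big|\ \le\ p(p-1)(2^{j+1}+|t|)^{p-2}|t|\ \le\ L_j,\qquad\text{where }L_j=p^23^p\mu_j^{p-2}|t|.
\]
Since $F(0,t)=0$, we have $|F(\theta g_{j,0},t)|\le2^jL_j$. Each of the $N-1$ differences in the definition of $\psi$ has absolute value at most $2^jL_j/N$. Counting both signs, level $j$ therefore contributes to $\norm{\psi(t)}_2^2$ at most
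\[
4\cdot2^{-jp}(2^jL_j)^2=4p^49^p\lambda_j^{p-2}|t|^p,\qquad\text{where }\lambda_j=\max\Big(\frac{2^j}{|t|},\frac{|t|}{2^j}\Big)\le\frac1\eta .
\]
The numbers $\lambda_j$ form at most two geometric progressions of ratio $2$. Using $2^{p-2}\ge p/2$, we get
\[
\sum_{j\in J(t)}\lambda_j^{p-2}\le\frac{2\eta^{2-p}}{1-2^{2-p}}\le\frac{2p}{p-2}\,\eta^{2-p},
\]
which completes the proof of (b).
\end{proof}

\representation*

\begin{proof}
Apply \cref{lem:scalar} with $\eta=\eps/204$. For $x,y\in\mathcal B$, whose coordinates lie in $[-5,5]$, let $\hat x=(\hat x_1,\dots,\hat x_d)$ and
\[
a(x)=\big(\norm{\hat x}_p^p,\,1,\,\phi(x_1),\dots,\phi(x_d)\big),\qquad
b(y)=\big(1,\,\norm{y}_p^p,\,\psi(y_1),\dots,\psi(y_d)\big).
\]
Let $c_i$ be the number given by (a) for the pair $(x_i,y_i)$, and let $c=(c_1,\dots,c_d)$. Then $\ip{a(x)}{b(y)}=\norm{c}_p^p$, and the triangle inequality in $\ell_p^d$ gives
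\[
\big|\norm{c}_p-\norm{x-y}_p\big|\le5\eta(\norm{x}_p+\norm{y}_p)+\eta\le51\eta=\eps/4 .
\]
So $\ip{a(x)}{b(y)}$ is at most $(1+\eps/4)^p$ on edges, and at least $(1+3\eps/4)^p$ on non-edges. These two values differ by at least $p\eps/2\ge\eps$.

By (b), we have $\norm{a(x)}_2^2\le25^p+1+2\cdot5^p\le4\cdot25^p$ and $\norm{b(y)}_2^2\le1+25^p+\Lambda5^p\le3\Lambda\cdot25^p$. Now \cref{lem:pad} provides a representation with
\[
\sigma^{-2}\le12\cdot625^p\Lambda\,\eps^{-2}\le\frac{p}{p-2}\Big(\frac{C_0}{\eps}\Big)^p
\]
for a suitable absolute constant $C_0$. Its cost is $O(dK)$.
\end{proof}

\section{From representations to data structures}\label{sec:ds}

We now prove \cref{thm:reduction}, first for queries which lie in $\mathcal B$, and then for all queries.

\subsection{Clustering}

Let $(u,v)$ be a representation in $\R^D$ with sensitivity $\sigma$, and let $m=\lceil2\pi^2\sigma^{-2}\ln(20n^2)\rceil$. Draw $m$ independent standard Gaussian vectors in $\R^D$. For a unit vector $w$, let $h(w)\in\{0,1\}^m$ record the signs of its inner products with them. The \emph{cluster} of a query $y\in\mathcal B$ is the word $h(v(y))$.

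\begin{lemma}\label{lem:cluster}
Let $Q\subseteq\mathcal B$ be a nonempty set of at most $n$ points. For each $\omega\in\{0,1\}^m$, let $x_\omega$ be a point $x\in Q$ minimizing the Hamming distance between $h(u(x))$ and $\omega$. Fix a query $y\in\mathcal B$ which has an edge to some point of $Q$, and let $\omega$ be its cluster. With probability at least $1-\frac1{10n}$, the pair $x_\omega y$ is an edge or a red edge.
\end{lemma}

\begin{proof}
A random hyperplane separates two unit vectors at angle $\beta$ with probability $\beta/\pi$~\cite{GW95}. For $x\in Q$, let $f(x)$ be the fraction of the $m$ positions on which $h(u(x))$ and $\omega$ differ. By Hoeffding's inequality and a union bound, with probability at least $1-2ne^{-m\sigma^2/(2\pi^2)}\ge1-\frac1{10n}$, every $x\in Q$ satisfies
\[
\Big|f(x)-\frac{d_S(u(x),v(y))}{\pi}\Big|<\frac{\sigma}{2\pi}.
\]
Assume that this holds. If $xy$ is an edge and $x'y$ is a non-edge, then $f(x)<f(x')$. Hence a minimizer of $f$ does not form a non-edge with $y$.
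\end{proof}

We call $(x_\omega)_\omega$ the \emph{table} of $Q$. It has $2^m=n^{O(\sigma^{-2})}$ entries and is filled by exhaustive search in time $n^{O(\sigma^{-2})}T$. A query computes its cluster in time $O(mT)$, and then reads one entry.

\subsection{Localization}

A table used at a large scale returns a point which is much closer to the query than the center of the ball. This point can serve as the center at the next scale.

\reduction*

\begin{proof}
By scaling, we may assume $r=1$. Let $J=\lceil\log(10d^2)\rceil$. If $n<J$, a linear scan meets the stated bounds, so we assume $n\ge J$.

During preprocessing, we shift the grid of side $10d$ uniformly at random. For each cell which meets $P$ we store one point of $P$ in that cell, and we sort these cells. For each scale $j\in\{2,\dots,J\}$ we then draw a new independent family of $m$ Gaussian vectors. For each $z\in P$, we use this family to build the table of
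\[
Q_{z,j}=\Big\{\frac{x-z}{2^{j-2}}\ :\ x\in P,\ \norm{x-z}\le5\cdot2^{j-2}\Big\},
\]
whose entries we store as pointers to $P$. There are fewer than $nJ$ tables, which gives the bound on space and preprocessing time.

Consider a query $q$, and let $x^*\in P$ satisfy $\norm{q-x^*}\le1$. We compute points $z_J,\dots,z_1$ of $P$ while maintaining $\norm{q-z_j}\le2^j$, and stop with a failure if this invariant is violated.

The grid separates $q$ from $x^*$ with probability at most $\norm{q-x^*}_1/(10d)\le1/10$. If it does not, let $z_J$ be the point stored for the cell of $q$, which we find by binary search. Then $\norm{q-z_J}\le\norm{q-z_J}_1\le10d^2\le2^J$.

Suppose that $z_j$ has been found for some $j\ge2$. The vector $y=(q-z_j)/2^{j-2}$ has norm at most $4$, so it belongs to $\mathcal B$. Moreover $\norm{x^*-z_j}\le2^j+1\le5\cdot2^{j-2}$. Thus $x^*$ gives a point of $Q_{z_j,j}$, and this point has an edge to $y$. Let $z_{j-1}$ be the entry for the cluster of $y$ in the table of $Q_{z_j,j}$. The point $z_j$ depends only on the grid and on the scales above $j$, so it is independent of the Gaussian vectors of scale $j$. By \cref{lem:cluster}, with conditional probability at least $1-\frac1{10n}$,
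\[
\norm{q-z_{j-1}}\le(1+\eps)2^{j-2}\le2^{j-1}.
\]

For $j=2$ this reads $\norm{q-z_1}\le1+\eps$, and we return $z_1$. The total failure probability is at most $\frac1{10}+\frac{J}{10n}\le\frac15$. The query time is $O(d\log n+JmT)$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Apply \cref{thm:reduction} to the representation of \cref{thm:rep}. In the space bound, the factors of $T$ which depend on $\eps$ are absorbed by $n^{O(\sigma^{-2})}$. The constant in this exponent is absorbed by taking $C$ sufficiently larger than $C_0$.
\end{proof}

\linear*

\begin{proof}
Split $P$ into $\lceil n/s\rceil$ groups of size at most $s=\lceil n^{\alpha/\kappa}\rceil$, and apply \cref{thm:main} to each group. The total space and preprocessing time are $\widetilde O(d)\cdot ns^{\kappa}=\widetilde O(d)\cdot n^{1+\alpha}$. We send a query to every group and return the closest of the answers. This succeeds whenever it succeeds in one fixed group containing a point within distance $r$ of the query.
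\end{proof}

\section{A lower bound for one probe}\label{sec:lower}

A \emph{one-probe data structure} consists of a random seed, independent of the input, and of $S$ cells of $w$ bits computed from $P$ and the seed. The query algorithm computes an address from $q$ and the seed, reads that cell, and outputs a point. No bound is placed on its running time. The table of \cref{lem:cluster}, with a point written in each cell, is such a structure.

In the hard instance, the query encodes about $\eps^{-p}$ independent guesses, and the task is to decide which guess is a data point. A short address can describe only few of the guesses.

\lowerbound*

\begin{proof}
Let $k=\lfloor(20\eps)^{-p}\rfloor$ and $\beta=k^{-1/p}$. Then $k\ge20$ and $20\eps\le\beta\le40\eps\le1/p$. Let $B=\lfloor n/2\rfloor$ and $L=\lceil16\ln B\rceil$. Two random words of $[4]^L$ agree on more than $L/2$ positions with probability at most $e^{-L/8}\le B^{-2}$. So there are words $c_1,\dots,c_B\in[4]^L$ which pairwise agree on at most $L/2$ positions.

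We index the $d=4kL$ coordinates by $[k]\times[L]\times[4]$. For $(i,b)\in[k]\times[B]$, let $x_{i,b}$ take the value $L^{-1/p}$ on the coordinates $(i,\ell,c_b(\ell))$ for $\ell\in[L]$, and the value $0$ elsewhere. For $a\in[B]^k$, let $q_a=\beta\sum_ix_{i,a_i}$. All these vectors have norm $1$. If $c_b$ and $c_{a_i}$ agree on a fraction $f$ of the positions, then
\[
\norm{q_a-x_{i,b}}_p^p=2-fg,\qquad\text{where }g=1+\beta^p-(1-\beta)^p\ge p\beta/2 .
\]
Define $r$ by $r^p=2-g=1-1/k+(1-\beta)^p$. Then $1/2\le r^p\le2$, so all our vectors have norm at most $2r$. The points $x_{i,a_i}$ are at distance $r$ from $q_a$. If $b\ne a_i$, then $f\le1/2$ and
\[
\norm{q_a-x_{i,b}}_p^p\ge r^p+\frac g2\ge r^p\Big(1+\frac{p\beta}{8}\Big)>r^p(1+2p\eps)\ge r^p(1+\eps)^p .
\]
Hence the valid answers to $q_a$ are exactly the points $x_{i,a_i}$ which belong to $P$.

Choose $a$ uniformly at random. Independently, put each $x_{i,b}$ in $P$ with probability $1/k$, these choices being mutually independent. We have $|P|\le n$ with probability $1-o(1)$, and we fill the cells arbitrarily when this fails. A valid answer exists with probability at least $1-1/e$. For large $n$, the algorithm therefore outputs a valid answer with probability at least $\frac23(1-\frac1e-o(1))>0.4$. We fix a seed for which this remains true.

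Let $A$ be the address read, which is a function of $a$, and let $Z$ be the content of that cell. Conditionally on $A$, the pair $(P,Z)$ is independent of $a$. Call $x_{i,b}$ \emph{likely} if $\mathbb P[a_i=b\mid A]\ge B^{-1/2}$, and \emph{revealed} if $\mathbb P[x_{i,b}\in P\mid A,Z]\ge0.1$. A valid answer is of one of the following three kinds.

\emph{The answer is not revealed.} The output is determined by $(a,Z)$, and $P$ has the same law given $(a,Z)$ as given $(A,Z)$. So the probability of outputting a point of $P$ which is not revealed is at most $0.1$.

\emph{The answer is revealed but not likely.} The indicator variables of the events $x_{i,b}\in P$ are mutually independent, and independent of $A$. So their mutual informations with $Z$, given $A$, sum to at most $w$. Each has prior mean $1/k\le0.05$. By Pinsker's inequality, the term for $x_{i,b}$ is at least $\frac1{200}$ times the probability that $x_{i,b}$ is revealed. The expected number of revealed points is thus at most $200w$. Given $(A,Z)$, a point which is not likely is among the $x_{i,a_i}$ with probability at most $B^{-1/2}$. This case has probability at most $200wB^{-1/2}$.

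\emph{The answer is likely.} Let $\lambda_i$ be the probability that $x_{i,a_i}$ is likely. For each address and each $i$, at most $\sqrt B$ points $x_{i,b}$ are likely. Hence the conditional entropy $H(a_i\mid A)$ is at most $1+(1-\lambda_i/2)\log B$. Summing over $i$ and using $H(a\mid A)\ge k\log B-\log S$, we get $\sum_i\lambda_i\le2(k+\log S)/\log B$. As $P$ is independent of $a$, this case has probability at most $\frac1k\sum_i\lambda_i$.

Adding the three bounds gives
\[
0.4\le0.1+\frac{200w}{\sqrt B}+\frac{2}{\log B}+\frac{2\log S}{k\log B}.
\]
Since $w\le n^{1/4}$, for large $n$ we obtain $S\ge B^{k/10}\ge n^{k/20}\ge n^{(20\eps)^{-p}/40}$.
\end{proof}

\section{Iterated norms}\label{sec:iterated}

We finish with the proof of \cref{thm:iterated}. We consider families of iterated spaces with fixed exponents and arbitrary dimensions. A \emph{kernel} on such a family assigns to each space a function $f(x,y)$ of two points of its unit ball.

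A kernel is \emph{linearizable} if for every $\eta>0$ there is a number $M$ with the following property. For each space of the family, of total dimension $d$, there are maps $a,b$ from its unit ball to a Euclidean space such that:
\begin{itemize}
\item $|f(x,y)-\ip{a(x)}{b(y)}|\le\eta$ for all $x,y$;
\item $\norm{a(x)}_2\le M$ and $\norm{b(y)}_2\le M$ for all $x,y$;
\item the dimension of the target and the time to evaluate $a,b$ are at most $(2d)^M$.
\end{itemize}
Adding $\pm(\norm{x}^p+\norm{y}^p)$ to a kernel preserves this property, since it takes only two more coordinates. We need two further closure properties.

\begin{lemma}\label{lem:compose}
If $f$ is a linearizable kernel with values in a fixed interval $[-K,K]$ and $g:\R\to\R$ is continuous, then $g\circ f$ is linearizable.
\end{lemma}

\begin{proof}
Choose a polynomial $\pi(z)=\sum_{i\le\ell}\gamma_iz^i$ within $\eta/2$ of $g$ on $[-K,K]$. Since $\pi$ is Lipschitz on $[-K-1,K+1]$, a sufficiently accurate linearization $(a,b)$ of $f$ satisfies $|\pi(\ip{a(x)}{b(y)})-g(f(x,y))|\le\eta$. Now $\pi(\ip{a}{b})$ is the inner product of $\bigoplus_i\gamma_ia^{\otimes i}$ and $\bigoplus_ib^{\otimes i}$. The degree and the coefficients of $\pi$ do not depend on $d$, so the required bounds hold.
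\end{proof}

\begin{lemma}\label{lem:sum}
Let $1\le p<\infty$. If $\norm{x-y}$ is linearizable on a family of spaces $X$, then it is linearizable on the family of all spaces $\ell_p^e(X)$.
\end{lemma}

\begin{proof}
For $s,t\in X$, let $F(s,t)=\norm{s-t}^p-\norm{s}^p-\norm{t}^p$. If $\mu$ and $\nu$ are the larger and the smaller of $\norm s$ and $\norm t$, the triangle inequality and the mean value theorem give
\begin{equation}\label{eq:cross}
|F(s,t)|\le C_p\,\nu\mu^{p-1},\qquad\text{where }C_p=p2^{p-1}+1 .
\end{equation}
Fix $0<\eta\le1/2$. By \cref{lem:compose}, the kernel $F$ is linearizable. Let $(a,b)$ be a linearization with error $\eta^{p+1}$ and bound $M$.

Let $j_0=\lfloor\log(\eta/e)\rfloor$. The \emph{levels} are the integers $j$ with $j_0\le j\le0$, and we put $\rho_j=2^{j+1}/\eta$. We define two maps $\phi,\psi$ on the unit ball of $X$, with one block of coordinates for each level.
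\begin{itemize}
\item If $\norm s<2^{j_0}$, then $\phi(s)=0$. Otherwise $s$ has a level $j$, defined by $2^j\le\norm s<2^{j+1}$, and $\phi(s)$ equals $\rho_j^{p/2}a(s/\rho_j)$ in block $j$ and zero elsewhere.
\item Let $J(t)$ be the set of levels $j$ with $\eta\norm t\le2^j\le\norm t/\eta$. Then $\psi(t)$ equals $\rho_j^{p/2}b(t/\rho_j)$ in each block $j\in J(t)$ and zero elsewhere.
\end{itemize}
The arguments of $a$ and $b$ lie in the unit ball, and
\begin{equation}\label{eq:lengths}
\norm{\phi(s)}_2^2\le M^2(2/\eta)^p\norm s^p,\qquad\norm{\psi(t)}_2^2\le2M^2(2/\eta^2)^p\norm t^p .
\end{equation}

Suppose that $s$ has a level $j\in J(t)$. As $F$ is homogeneous of degree $p$, the inner product $\ip{\phi(s)}{\psi(t)}$ differs from $F(s,t)$ by at most $\rho_j^p\eta^{p+1}\le2^p\eta\norm s^p$. In all other cases the inner product is zero, and either $\nu\le2\eta\mu$ or $\norm s\le\eta/e$. By \eqref{eq:cross}, we always have
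\[
|F(s,t)-\ip{\phi(s)}{\psi(t)}|\le(2^p+2C_p)\,\eta\,\big(\norm s^p+\norm t^p+1/e\big).
\]

Now let $x,y$ lie in the unit ball of $\ell_p^e(X)$, and concatenate the vectors $\phi(x_i)$ and the vectors $\psi(y_i)$. By \eqref{eq:lengths}, the two resulting vectors have lengths bounded independently of the dimensions. Their inner product is within $3(2^p+2C_p)\eta$ of $\sum_iF(x_i,y_i)$. There are $O(\log(2e/\eta))$ levels, so the dimension and the running time stay polynomial. Since $\eta$ is arbitrary, the kernel $\norm{x-y}^p=\norm x^p+\norm y^p+\sum_iF(x_i,y_i)$ is linearizable. We conclude with \cref{lem:compose} and $g(z)=|z|^{1/p}$.
\end{proof}

\iterated*

\begin{proof}
On $\R$, the kernel $x-y=\ip{(x,1)}{(1,-y)}$ is linearizable, and so is $|x-y|$ by \cref{lem:compose}. Applying \cref{lem:sum} $k$ times shows that $\norm{x-y}$ is linearizable on our family of spaces. Take a linearization $(a,b)$ with error $\eps/20$ and bound $M$.

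For $x,y\in\mathcal B$, the value $\ip{a(x/5)}{b(y/5)}$ is at most $1/5+\eps/20$ on edges and at least $1/5+3\eps/20$ on non-edges. By \cref{lem:pad}, the local trigraph has a representation with sensitivity $\eps/(10M^2)$ and cost $(2d)^{O(1)}$. Iterated norms satisfy $\norm x_\infty\le\norm x\le\norm x_1$, so \cref{thm:reduction} applies.
\end{proof}

\end{document}
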